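\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\bQ}{\mathbf Q}
\newcommand{\var}{\operatorname{Var}}\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Av}{\operatorname{Av}}

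\begin{document}
\title{Brownian scaling limit for the droplets of the FA-2f model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fredrickson--Andersen two-spin facilitated model (FA-2f) is believed to relax at low temperature through the diffusion of rare critical droplets, which occasionally branch and coalesce. We prove that, in every dimension $d\ge3$, the droplets of the stationary model converge to a Poisson system of independent Brownian motions as the density of infection vanishes. If $\rho$ is the density of droplets, a tagged droplet satisfies an invariance principle, with a single diffusion coefficient $\rho^{o(1)}$, on all time scales between $\rho^{-o(1)}$ and $\rho^{-1+o(1)}$. It first branches or meets another droplet at time $\rho^{-1+o(1)}$. The proof shows that nearly all critical droplets of bootstrap percolation are mobile, and that the mean displacement of a droplet is both noise stable and noise sensitive as a function of its environment.
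\end{abstract}
\maketitle

\section{Introduction}
In this work we derive a scaling limit for FA-2f, the basic example of a cooperative kinetically constrained model (KCM). It was introduced by Fredrickson and Andersen \cite{FA} as a model of the glass transition. Each site of $\Z^d$ is infected or healthy. At rate one, every site with at least two infected neighbours is resampled, becoming infected with probability $q$. The process is reversible w.r.t.\ the Bernoulli($q$) product measure $\pi$ and has a positive spectral gap for all $q>0$ \cite{CMRT}. We refer to \cite{HT} for background.

No finite set of infections can travel on its own, so the dynamics becomes extremely slow as $q\to0$. Reiter \cite{Reiter} proposed that it is driven by rare mobile regions. Toninelli, Biroli and Fisher \cite{TBF} argued that these are the critical droplets of two-neighbour bootstrap percolation \cite{AL,Holroyd,BBM,BBDM}, that they rearrange themselves on a time scale much shorter than their inverse density, and that they move diffusively. Hartarsky, Martinelli and Toninelli studied the coalescing and branching simple symmetric exclusion process (CBSEP) in \cite{CBSEP} as an effective model for such droplets. With its help they established in \cite{HMT} the predicted sharp threshold for the infection time of the origin.

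In those works CBSEP enters through a Poincar\'e inequality, which bounds time scales but does not describe the actual motion of the droplets. Our purpose is to describe that motion. For $d\ge3$ we show that a droplet converges to Brownian motion (Theorem \ref{th:1}) and that different droplets become independent (Theorem \ref{th:2}). To our knowledge, this is the first low temperature scaling limit for the dynamics of FA-2f.

\subsection{Droplets and their trajectories}
Fix $d\ge3$ and identify a configuration $\eta$ with its set of infections. A set is \emph{empty} if it contains no infection and \emph{occupied} otherwise. We write $\eta^y$ for $\eta$ flipped at $y$, and call the flip \emph{legal} if $y$ has at least two infected neighbours. Distances are taken in the supremum norm unless otherwise stated. Set
\[
m=(-\log(1-q))^{-1/(d-1)},\qquad \ell=\lceil q^{-3}\rceil .
\]

A \emph{box} $B$ is a product of $d$ intervals of $\Z$. Let $a(B)=(a_i(B))_{i\le d}$ be its side lengths and $\phi(B)$ their sum. The \emph{closure} $[\eta]$ is the smallest superset of $\eta$ which contains every site having two neighbours in it. The box $B$ is \emph{internally spanned} if $[\eta\cap B]=B$, an event we denote by $\cI(B)$. A \emph{droplet} is an internally spanned box with $\ell\le\phi(B)<2\ell$.

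Droplets occur in clusters of overlapping boxes, and we select one point per cluster. A site $x$ is a \emph{marker} if it is the lowest corner of a droplet and is lexicographically first among such corners within distance $10\ell$ of $x$. Call this event $\cM_x$. It depends only on the sites within distance $12\ell$ of $x$. The \emph{density of droplets} is
\[
\rho=\pi(\cM_0).
\]

Distinct markers are more than $10\ell$ apart, so a marker can be followed in time. After each flip we move it to the marker of the new configuration within distance $5\ell$, and declare it \emph{lost} if there is none. Call a site \emph{crowded} if two disjoint droplets lie within distance $1000\ell$ of it. The \emph{lifetime} $\zeta$ of a marker is the first time at which it is lost or its position is crowded. A marker can only be lost in the presence of two disjoint droplets (Lemma \ref{lem:marker}), so $\zeta$ is the first time at which the droplet branches or meets another one. We write $X_t$ for the position of the marker, stopped at time $\zeta$.

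\subsection{Relationship with homogenisation}
For a fixed reversible environment process, invariance principles follow from the method of Kipnis and Varadhan \cite{KV}. Here we cannot let $t\to\infty$ before $q\to0$, since a droplet keeps its identity only for a time of about $1/\rho$. Meanwhile, the available upper and lower bounds on its mobility differ by a diverging factor $\rho^{-o(1)}$. We therefore need homogenisation to occur on a scale polynomial in this contrast. For elliptic equations a quasi-polynomial scale was obtained by Armstrong and Kuusi \cite{AK}, and a polynomial one by Armstrong, Kuusi and Loher \cite{AKL}.

Those results concern a given coefficient field, whereas a droplet rewrites its environment as it moves, and we argue differently. Reversibility bounds the total influence of the environment on the mean displacement. On the other hand, for $d\ge3$ the trajectory can be simulated while reading each part of the environment with small probability. By the inequality of Schramm and Steif \cite{SS}, a function with both properties is nearly constant.

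\section{Preliminaries}
Throughout, $q$ is small and $C$ denotes a constant depending only on $d$, which may change from line to line. Note that $\ell\le m^C$.

\subsection{Bootstrap percolation}
We recall some standard facts (see \cite{AL,Holroyd,BBM}). Two boxes \emph{interact} if their graph distance is at most $2$. In that case $B=[B_1\cup B_2]$ is the smallest box containing both, and
\begin{equation}\label{eq:span}
a_i(B)\le a_i(B_1)+a_i(B_2)+1,\qquad \phi(B)\le\phi(B_1)+\phi(B_2).
\end{equation}
The closure of a finite set is a union of non-interacting internally spanned boxes, and it is preserved by legal flips.

Every internally spanned box is the root of a \emph{merging tree}. This is a binary tree of boxes whose leaves are distinct infected sites, and in which every other node is the closure of two strictly smaller interacting children. Its \emph{main branch} is obtained by always following a child with the larger value of $\phi$. By \eqref{eq:span}, the main branch of $B$ contains a box with $k\le\phi<2k$ for each $1\le k\le\phi(B)$. In particular, whether a box contains a droplet is unaffected by flips which are facilitated from inside it.

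A \emph{slice} of a box is its intersection with a coordinate hyperplane. An internally spanned box cannot have two consecutive empty slices. Let
\[
\beta(u)=\frac{u+\sqrt{u(4-3u)}}2,\qquad g(z)=-\log\beta(1-e^{-z}),\qquad \lambda_d=\int_0^\infty g(u^{d-1})\,du .
\]
For a sequence of $k$ disjoint sets with $zm^{d-1}$ sites each, \cite[Lemma 6]{BBM} gives
\begin{equation}\label{eq:gap}
e^{-kg(z)}\le\pi(\text{no two consecutive sets are empty})\le e^{-(k-1)g(z)}.
\end{equation}
Since $\beta'\ge0$, $\beta'(1)=0$, $\beta''\le-1$ and $\sqrt u\le\beta(u)\le\frac32\sqrt u$, the function $g$ is decreasing and
\begin{equation}\label{eq:g}
g''(z)\ge e^{-2z},\qquad |g(z)+\tfrac12\log z|\le1\ \ (z\le1),\qquad g(z)\le Ce^{-2z}\ \ (z\ge1).
\end{equation}

\subsection{Reversible chains}
Let $(Z_t)$ be a finite Markov chain, reversible w.r.t.\ $\mu$, with Dirichlet form $\cE$. Let $\tau$ be an independent exponential time of rate $\theta$. The minimum of $\mu(f^2)+\cE(f)/\theta$ over functions $f\ge1$ on a set $\cA$ is the probability of reaching $\cA$ before $\tau$. Thus, for any such $f$,
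\begin{equation}\label{eq:hit}
\P_\mu(Z\text{ visits $\cA$ before }\tau)\le\mu(f^2)+\cE(f)/\theta .
\end{equation}
In particular, for any function $f$ and $a>0$,
\begin{equation}\label{eq:max}
\P_\mu\Big(\sup_{s\le t}|f(Z_s)|\ge a\Big)\le ea^{-2}\big(\mu(f^2)+t\cE(f)\big).
\end{equation}

\subsection{Influence and revealment}
Let $G$ be a function of finitely many independent variables $\omega=(\omega_Y)$, with Hoeffding decomposition $G=\sum_SG_S$. Let $\Pi_Y$ be the operator averaging over $\omega_Y$. The \emph{total influence} of $G$ is
\[
\Inf(G)=\sum_Y\E[G(1-\Pi_Y)G]=\sum_S|S|\,\E G_S^2 .
\]
The next lemma is a form of the Schramm--Steif inequality \cite{SS}. We recall their argument, since our variables are not bits.

\begin{lem}\label{lem:SS}
Suppose that a randomised algorithm reads the variables one at a time, reads each given one with probability at most $p$, and returns $F\in[-1,1]$. Then $G=\E[F\,|\,\omega]$ satisfies $\var(G)\le k^2p+\Inf(G)/k$ for all integers $k\ge1$.
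\end{lem}
\begin{proof}
Let $G_j=\sum_{|S|=j}G_S$ with $j\ge1$. Let $J$ be the set of variables read, and let $\cF$ be generated by the whole run. Given $\cF$, the unread variables keep their law, and the components of $G_j$ of degree $j$ in these variables are the $G_S$ with $S\cap J=\varnothing$. Hence
\[
\E[G_j^2|\cF]\ge\E[G_j|\cF]^2+\sum_{|S|=j,\ S\cap J=\varnothing}\E G_S^2 .
\]
Taking expectations gives $\|\E[G_j|\cF]\|_2^2\le jp\,\E G_j^2$. Since $\E G_j^2=\E[FG_j]\le\|\E[G_j|\cF]\|_2$, we get $\E G_j^2\le jp$. The levels $j>k$ contribute at most $\Inf(G)/k$.
\end{proof}

\section{Main results}
Our first theorem describes a tagged droplet. Convergence of trajectories refers to the locally uniform topology.

\begin{mainthm}\label{th:1}
Let $d\ge3$. There exist $c=c(d)>0$ and $D=D(q)$ with $|\log D|\le m^{1-c}$ such that the following hold as $q\to0$, for FA-2f on $\Z^d$ started from $\pi(\cdot\,|\,\cM_0)$ and the marker initially at the origin.
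\begin{enumerate}
\item The density of droplets satisfies $|\log\rho+d\lambda_dm|\le m^{1-c}$.
\item With probability tending to one, $|\log(\rho\zeta)|\le m^{1-c}$.
\item For any $t=t(q)$ with $e^{m^{1-c}}\le t\le\rho^{-1}e^{-m^{1-c}}$, the process $\big(X_{st}/\sqrt{2Dt}\big)_{s\ge0}$ converges in law to a standard Brownian motion in $\R^d$.
\end{enumerate}
\end{mainthm}

The leading term in (a) is that of \cite{BBM,BBDM}. Part (c) covers all times between $\rho^{-\varepsilon}$ and $\rho^{-1+\varepsilon}$ with the same $D$. By (b), the exponent $-1$ cannot be improved.

Our second theorem concerns all the droplets of the stationary process, on the scale of their mutual distance. Let $X^x$ be the trajectory of the marker initially at $x$.

\begin{mainthm}\label{th:2}
Let $d\ge3$, start FA-2f on $\Z^d$ from $\pi$ and set $t=\rho^{-2/d}/(2D)$. For every cube $O\subset\R^d$, the random finite set of trajectories
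\[
\Big\{\big(\rho^{1/d}X^x_{st}\big)_{s\ge0}:\ x\text{ is a marker at time $0$ and }\rho^{1/d}x\in O\Big\}
\]
converges in law, as $q\to0$, to a system of independent standard Brownian motions started from a Poisson point process of unit intensity on $O$.
\end{mainthm}

\begin{rem}
The theorems establish the diffusive part of the CBSEP picture, but they locate the time of the first interaction only on the exponential scale. We do not obtain a limit including branching and coalescence. We also do not treat $d=2$, where the revealment bound \eqref{eq:rev} gives no gain.
\end{rem}

Section \ref{sec:local} proves a Poincar\'e inequality for a box containing a droplet. Section \ref{sec:self} deduces that the mean displacement hardly depends on the environment. The theorems follow in Section \ref{sec:clt}. The bootstrap percolation estimates are left to the Appendix.

\medskip\noindent\textbf{Notation.} Let $\gamma=1/(200d^2)$ and $\kappa=\gamma/(8d)$, and fix $\alpha>0$ sufficiently small depending on $d$. We use the lengths and counts
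\[
b=\lceil\sqrt m\,\rceil,\qquad w=m^{1-\kappa},\qquad L=m\log m,\qquad K=\lceil L/b\rceil,\qquad N_0=m^{1-\alpha/(2d)},
\]
and the exponential scales
\[
\Lambda=e^{m^{1-\gamma}},\qquad\delta=e^{-m^{1-\gamma/2}},\qquad\Gamma=e^{m^{1-\alpha/(4d)}},\qquad\rho_0=e^{-d\lambda_dm}.
\]
Each term of the list $m,\ \Lambda,\ 1/\delta,\ \Gamma,\ 1/\rho_0$ eventually exceeds every fixed power of the preceding one. Theorem \ref{th:1} will hold with $c=\alpha/(5d)$.

\section{Local relaxation---Proof of Theorem \ref{th:1}(a)}\label{sec:local}
The idea of moving a droplet by means of a smaller droplet travelling inside it comes from \cite{HMT}, where it is applied to a specially designed event. We need to treat nearly all droplets, and for this we use a deterministic version of the mechanism.

\subsection{Mobile boxes}
An \emph{operation} is either the flip of a site, legal or not, or a \emph{rotation}, that is, a cyclic shift of the content of a box along one axis by an arbitrary amount. An \emph{$N$-path} from $\eta$ is a sequence of legal flips along which every configuration is within $N$ operations of $\eta$. It is \emph{within} a box if all the flips, facilitating infections and operations involved lie in that box. A site $y$ is \emph{$N$-accessible} in $\eta$ if some $N$-path leads from $\eta$ to $\eta\cup\{y\}$.

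A path remains legal if it is reversed, or if some sites are kept infected throughout. This has two consequences which we use freely. If an $N$-path from $\eta$ infects $y$ at some point, then $y$ is $(N+1)$-accessible. Moreover, any $k$ sites which are $N$-accessible can be added to $\eta$, or removed again, while staying within $N+k$ operations of $\eta$.

A slice is \emph{adjacent} to a box $U$ if it is disjoint from $U$ and their union is a box.

\begin{lem}\label{lem:access}
Suppose that all sites of a box $U$ are $N$-accessible.
\begin{enumerate}
\item If a slice $F$ adjacent to $U$, or the next parallel slice, contains an $N$-accessible site, then all sites of $F$ are $(N+C)$-accessible.
\item If a box $B$ interacts with $U$ and all its sites are $N$-accessible, then all sites of $U'=[U\cup B]$ are $\big(N+C(\phi(U')-\phi(U))\big)$-accessible.
\end{enumerate}
Moreover, all sites of an internally spanned box $B$ are $C\phi(B)$-accessible.
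\end{lem}
\begin{proof}
Let $z,z'\in F$ be neighbours and $u,u'$ their neighbours in $U$. We pass from $\eta\cup\{z\}$ to $\eta\cup\{z'\}$ by adding $u,u'$, infecting $z'$, restoring $z$ and restoring $u,u'$. All these configurations are within $N+C$ operations of $\eta$, so the extra infection can travel throughout $F$. An accessible site in the next slice, together with a site of $U$, infects a site of $F$. This proves (a).

If $B\not\subset U$, then some slice adjacent to $U$ and contained in $U'$ has a site which belongs to $B$ or has a neighbour in $B$. That site is $(N+C)$-accessible. We add the slice to $U$ using (a) and iterate, which gives (b). The last assertion follows by induction along a merging tree, taking for $U$ the larger child.
\end{proof}

A box $H$ with sides at least $3$ is \emph{$N$-mobile} in $\eta$ if its content has the following two properties.
\begin{enumerate}[label=(M\arabic*)]
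\item All sites of $H$ are $N$-accessible within $H$.
\item For every adjacent slice $F$ and every non-empty content of $F$, some $N$-path within $H\cup F$ performs the rotation which moves the content of $H$ one step towards $F$ and the content of $F$ to the opposite end.
\end{enumerate}
A fully infected cube of side $3$ is $C$-mobile.

Let $H\subset R$ be boxes, and let $H_j$, $R_j$ be their projections on the $j$-th axis. The \emph{sections} of $(H,R)$ in direction $i$ are the sets
\[
\{x:\ x_i=k,\text{ and $x_j$ is an interior point of $H_j$ for all }j\ne i\},\qquad k\in R_i\setminus H_i .
\]
They form $2d$ \emph{tubes}, possibly void, each ordered away from $H$. A \emph{defect} is an empty section which is the last of its tube or is followed by an empty section. The pair $(H,R)$ is \emph{traversable} if it has no defect. This is an increasing event, and it can be enforced by infecting one site in each defect.

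\begin{lem}\label{lem:extend}
If $H$ is $N$-mobile and $(H,R)$ is traversable, then $R$ is $(N+C)$-mobile.
\end{lem}
\begin{proof}
Extending one coordinate at a time, we may assume that $R$ extends $H$ along the first axis only. Call such an extension \emph{loose} if it has no defect when sections are replaced by whole slices.

\emph{Step 1: \textup{(M1)} holds for every loose extension.} Let $F_1,F_2,\dots$ be the slices on one side of $H$. We move the content of $H$ across them using (M2). If $F_k$ is empty, then $F_{k+1}$ is occupied, so by Lemma \ref{lem:access}(a) we can first add an infection to $F_k$. If $k\ge2$, we remove it after the rotation in the same way, using the content of $F_{k-1}$, which is occupied and now lies just behind. After $k$ steps the configuration differs from the initial one by one rotation and at most one flip. Once the moving box covers a given site, (M1) for $H$ infects it.

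\emph{Step 2: \textup{(M2)} along the first axis.} Now $R\cup F$ is a loose extension of $H$. We bring the content of $F$ next to $H$ by exchanging consecutive slices, apply (M2) to $H$, and bring that content to the far end by further exchanges. Inserting an occupied slice in a tube creates no defect, so all the extensions seen between exchanges are loose. To exchange two slices, infect a site in each of them on a common line, exchange the other pairs of sites in lexicographic order, and finally set that line to its target value. Every flip is between two loose configurations, so Step 1 performs it. A lexicographic initial segment of a box is a union of at most $d$ boxes. Hence the configurations between these flips are within $C$ operations of the initial one.

\emph{Step 3: \textup{(M2)} along another axis, say the second.} Let $F_H$ be the part of $F$ adjacent to $H$. By Step 1 and Lemma \ref{lem:access}(a), we may add an infection to $F_H$. Consider the lines of $R\cup F$ which are parallel to the second axis and avoid $H$. We rotate them in lexicographic order, each by successive exchanges of neighbouring sites, always infecting before healing. An infection lying in a section of $(H,R)$ moves by at most one step, so it stays in its slice of $R$. Thus $R$ remains loose and $F$ remains occupied, so every flip can be performed. Again we stay within $C$ operations of the initial configuration between flips. Next apply (M2) to $H$ and $F_H$. The extra infection now lies in an occupied slice adjacent to the shifted copy of $R$, and we remove it in the way it was added.
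\end{proof}

A \emph{growth sequence} is a sequence of boxes $T_0\subset T_1\subset\dots\subset T_n$ in which $T_0$ is an infected site and $T_j=[T_{j-1}\cup B_j]$, for some internally spanned box $B_j$ interacting with $T_{j-1}$ and satisfying $\phi(B_j)<w$.

\begin{lem}\label{lem:growth}
Let $(T_j)_{j\le n}$ be a growth sequence and $T_0\subset H\subset T_n$. If $H$ is $N$-mobile and $(H,T_n)$ has at most $N'$ defects, then all sites of $T_n$ are $(N+C(N'+w))$-accessible.
\end{lem}
\begin{proof}
Let $U_j=[H\cup T_j]$, and let $Y_j$ contain one site of each defect of $(H,U_j)$. Then $|Y_j|\le N'+2d$ and $Y_0=\varnothing$. In $\eta\cup Y_j$ the box $U_j$ is $(N+C)$-mobile by Lemma \ref{lem:extend}. By Lemma \ref{lem:access}, all sites of $U_{j+1}=[U_j\cup B_{j+1}]$ are then $(N+Cw)$-accessible. We can therefore pass from $\eta\cup Y_j$ to $\eta\cup Y_j\cup Y_{j+1}$, and then to $\eta\cup Y_{j+1}$, within $N+C(N'+w)$ operations of $\eta$. In $\eta\cup Y_n$ all sites of $T_n$ are $(N+C)$-accessible.
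\end{proof}

\subsection{Standard and typical droplets}
Let $m_n=3+nb$. A \emph{standard sequence} $\bQ$ consists of cubes $Q_0\subset\dots\subset Q_{K+1}$, where $Q_n$ has side $m_n$ for $n\le K$ and $Q_{K+1}$ has side $2\ell+1$. Let $\cS_\bQ$ be the event that $Q_0$ is fully infected and all pairs $(Q_n,Q_{n+1})$ are traversable. It implies that $Q_{K+1}$ contains a droplet.

Fix a cube $W$ of side between $100\ell$ and $300\ell$. For a standard sequence inside $W$ we set $Q_{K+2}=W$, and write $\cS_\bQ^W$ for the event that $\cS_\bQ$ occurs and $(Q_{K+1},W)$ is traversable too. By Lemma \ref{lem:extend}, $W$ is then $CK$-mobile. Two sequences are \emph{neighbours} if they differ by a unit shift of one cube. Any two sequences in $W$ are joined by at most $m^C$ such shifts, as one sees by pushing the cubes to the lowest corner, starting from the smallest.

\begin{lem}\label{lem:overlap}
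If $\bQ,\bQ'$ are equal or neighbours, then $\pi(\cS_\bQ^W\cap\cS_{\bQ'}^W)\ge\rho_0m^{-CK}$.
\end{lem}
\begin{proof}
For $n\ge1$ we have $Q'_{n-1}\subset Q_n$. Reduce each section of $(Q_n,Q_{n+1})$ to its part facing the interior of $Q'_{n-1}$. This part also lies in the section of $\bQ'$ in the same hyperplane. By \eqref{eq:gap} and \eqref{eq:g}, the probability that none of these tubes has two consecutive empty reduced sections is at least
\[
\exp\Big(-db\sum_{n=1}^{K-1}g\Big(\Big(\frac{m_{n-1}-2}m\Big)^{d-1}\Big)-C\ell\, g\big(\tfrac12(\log m)^{d-1}\big)\Big)\ge\rho_0m^{-Cb}.
\]
On this event, a defect of $\bQ$ or $\bQ'$ can only lie in a hyperplane which meets $Q_1$ or is within distance $2$ of an end of a tube. It suffices to infect a fixed set of $C(K+b)$ further sites, and we conclude by the Harris inequality.
\end{proof}

Let $\cG_W$ be the event that $W$ contains a droplet at distance at least $3\ell$ from its complement. The following proposition is proved in the Appendix.

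\begin{prop}\label{prop:typical}\leavevmode
\begin{enumerate}
\item If $dL\le\phi(B)\le2dL$, then $\pi(\cI(B))\le\rho_0e^{m^{1-2\gamma}}$.
\item Outside an event of probability at most $\rho_0\delta^2$, every $\eta\in\cG_W$ is joined to $\bigcup_\bQ\cS^W_\bQ$ by a $CN_0$-path within $W$.
\end{enumerate}
\end{prop}

Every droplet contains a box as in (a), and disjoint boxes are spanned independently. If $\cS_\bQ$ occurs around an uncrowded site, then the nearby droplets pairwise intersect and the first of their lowest corners is a marker. Together with Lemma \ref{lem:overlap}, this gives
\begin{equation}\label{eq:rho}
\rho=\rho_0e^{O(m^{1-2\gamma})},\qquad\pi(\cS_\bQ)=\rho_0e^{O(m^{1-2\gamma})},
\end{equation}
which proves Theorem \ref{th:1}(a). Similarly, for $r\ge\ell$,
\begin{equation}\label{eq:two}
\pi(\text{there are disjoint droplets within distances $2000\ell$ and $r$ of $0$})\le(r/\ell)^d\Lambda\rho^2 .
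\end{equation}

\subsection{A Poincar\'e inequality}
For a function $f$ of the configuration in $W$, let
\[
\cD_W(f)=\sum\pi(\eta)\big(f(\eta^y)-f(\eta)\big)^2,
\]
where the sum runs over the configurations $\eta$ in $W$ containing a droplet and the flips which are legal within $W$.

\begin{prop}\label{prop:poincare}
For every such $f$ with $|f|\le1$ there is a constant $\bar f\in[-1,1]$ such that, for all standard sequences $\bQ$ in $W$,
\begin{align}
\pi\big((f-\bar f)^2\,\big|\,\cS_\bQ\big)&\le\Lambda\rho^{-1}\cD_W(f)+\rho^3,\label{eq:P1}\\
\pi\big((f-\bar f)^2\mathbf 1_{\cG_W}\big)&\le\Gamma\cD_W(f)+\delta\rho.\label{eq:P2}
\end{align}
\end{prop}
\begin{proof}
There are at most $m^C$ operations in $W$, and each changes $\pi$ by a factor at most $m^C$. Suppose that each $\eta$ in a set $\cA$ contains a droplet and is joined to some $\Phi(\eta)$ by an $N$-path within $W$. After erasing loops, each path has length at most $m^{CN}$, and each flip is used by at most $m^{CN}$ paths. By the Cauchy--Schwarz inequality,
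\begin{equation}\label{eq:paths}
\sum_{\eta\in\cA}\pi(\eta)\big(f(\eta)-f(\Phi(\eta))\big)^2\le m^{CN}\cD_W(f),\qquad\pi(\Phi^{-1}(\eta'))\le m^{CN}\pi(\eta').
\end{equation}

Write $\cS=\cS^W_\bQ$, and order $W$ so that each tube is listed consecutively, section by section. Given $\eta,\eta'\in\cS$, exchange their first $k$ coordinates. The two resulting configurations have at most $C$ defects, which we fill. This gives a pair in $\cS^2$ which determines $(\eta,\eta')$ up to $m^C$ choices, and whose weight is within a factor $m^C$ of that of $(\eta,\eta')$. As $k$ increases, the first configuration of the pair goes from $\eta$ to $\eta'$ by flips inside $\cS$, provided we always infect before healing. The usual canonical path bound gives
\[
\pi(\cS)\var(f\,|\,\cS)\le m^C\sum_{y}\sum_{\eta:\ \eta,\eta^y\in\cS}\pi(\eta)\big(f(\eta^y)-f(\eta)\big)^2\le m^{CK}\cD_W(f).
\]
The last step is \eqref{eq:paths}, since $W$ is $CK$-mobile on $\cS$. By Lemma \ref{lem:overlap}, the squared difference between the conditional means of $f$ for two neighbouring sequences is at most $m^{CK}\cD_W(f)/\rho_0$. Let $\bar f$ be one of these means. Then, for all $\bQ$,
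\begin{equation}\label{eq:P0}
\pi\big((f-\bar f)^2\,\big|\,\cS^W_\bQ\big)\le m^{CK}\cD_W(f)/\rho_0 .
\end{equation}
The pair $(Q_{K+1},W)$ fails to be traversable with probability less than $\rho^4$, independently of $\cS_\bQ$. Thus \eqref{eq:P1} follows from \eqref{eq:rho}.

For \eqref{eq:P2}, apply \eqref{eq:paths} to the paths of Proposition \ref{prop:typical}(b), and sum \eqref{eq:P0} over the at most $m^{CK}$ sequences. By \eqref{eq:rho}, the resulting constant is at most $m^{CN_0}\le\Gamma$. The exceptional event contributes at most $4\rho_0\delta^2\le\delta\rho$.
\end{proof}

\section{Self-averaging}\label{sec:self}
From now on we work on the torus $\T$ of side $\lceil\rho^{-3}\rceil$, and $\Av$ denotes the average over $x\in\T$.

\subsection{The tagged and reduced chains}
The environment of a droplet is not frozen, but its own dynamics is simple. A \emph{rattler} is an internally spanned box $B$ with $\phi(B)<\ell$ which interacts with no box $B'$ that has $\phi(B')<\ell$ and is internally spanned in $\eta\setminus B$. The rattlers containing a site are determined by the configuration within distance $3\ell$ of it.

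\begin{lem}\label{lem:rattler}\leavevmode
\begin{enumerate}
\item Distinct rattlers do not interact.
\item Replacing the content of a rattler by another content spanning it does not change the set of rattlers. A legal flip in a rattler is facilitated from inside it, and is such a replacement.
\item A site with two infected neighbours lies in a rattler or in a droplet.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B$ be a rattler and $B'$ an internally spanned box with $\phi(B')<\ell$ which interacts with $B$. We claim that $B'\subset B$. Indeed, no box of $[(\eta\cap B')\setminus B]$ interacts with $B$. The union of these boxes and $B$ is therefore closed, and so contains $B'$. Since $B'$ is connected and interacts with $B$, it lies in $B$. This gives (a).

After a replacement, $B$ is still a rattler. Suppose that another rattler $B_1$ ceased to be one because of a box $B'$. Then $B'\not\subset B$ by (a), so $B'$ does not interact with $B$ by the claim. Its content is thus unchanged, a contradiction. By symmetry no rattler is created. No infection outside $B$ interacts with $B$, which gives the rest of (b).

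For (c), take a maximal internally spanned box $B$ with $\phi(B)<\ell$ containing the site. If it fails to be a rattler because of $B'$, then $[B\cup B']$ is a droplet, by maximality and \eqref{eq:span}.
\end{proof}

Allowing only the flips in rattlers defines the \emph{rattler dynamics}. It runs an independent chain in each rattler and is reversible w.r.t.\ $\pi$. We denote its Dirichlet form by $\cD^{\rm rat}$.

\begin{lem}\label{lem:marker}
A marker $x$ is not lost in a legal flip unless the new configuration has two disjoint droplets within distance $20\ell$ of $x$.
\end{lem}
\begin{proof}
Let $B$ be a droplet with lowest corner $x$. After the flip, $B$ is still in the closure of the infections within distance $1$ of it, so this neighbourhood contains a droplet. If the droplets within distance $20\ell$ of $x$ pairwise intersect, then the first of their lowest corners is within distance $4\ell$ of $x$, and it is a marker.
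\end{proof}

We define two chains on the pairs $(x,\eta)$ with $\eta\in\cM_x$. The \emph{tagged chain} runs FA-2f and follows the marker $x$, suppressing any flip in which it would be lost. The \emph{reduced chain} also suppresses a transition $(x,\eta)\to(x',\eta^y)$ if $y$ lies in no rattler and is at distance more than $10\ell$ from both $x$ and $x'$. In effect, it freezes the other droplets.

Both rules are symmetric. Hence both chains are reversible w.r.t.\ the measure $\mu$ under which $x$ is uniform and $\eta$ has law $\mu_x=\pi(\cdot\,|\,\cM_x)$. We write $\cL,\cE$ for the generator and Dirichlet form of the reduced chain, and add a star for the tagged chain, so that $\cE\le\cE^*$. We decompose $\cE=\Av\cE_x$, where $\cE_x$ collects the transitions out of position $x$, weighted by $\mu_x$.

Call a transition \emph{near} if $|y-x|\le20\ell$ and \emph{far} otherwise. The rate and the new position of a near transition depend only on the sites within distance $25\ell$ of $x$. Far transitions do not change $x$, and in the reduced chain they are exactly those of the rattler dynamics.

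\subsection{Forgetting the internal state}
Let $W_x$ and $W'_x$ be the cubes centred at $x$ with radii $50\ell$ and $100\ell$. Fix a standard sequence whose largest cube is centred at $0$, and let $\cS_x$ be the translate by $x$ of the corresponding event. Given a function $u$ on the state space with $|u|\le1$, set $u_x(\eta)=u(x',\eta)$ if there is exactly one marker $x'$ within distance $200\ell$ of $x$, and $u_x(\eta)=0$ otherwise. Define
\[
\bar u_x(\eta)=\pi\big(u_x\,\big|\,\cS_x,\ \eta\setminus W_x\big),\qquad e_x(u)=\rho+\sum_{|x'-x|\le200\ell}\cE_{x'}(u).
\]
Thus $\bar u_x$ is obtained by inserting a standard droplet at $x$. It is defined for every $\eta$ and does not depend on $\eta\cap W_x$. We write $\bar u$ for the function $(x,\eta)\mapsto\bar u_x(\eta)$.

\begin{lem}\label{lem:coarse}
For $|x'-x|\le5\ell$ we have
\begin{align}
\pi\big((\bar u_{x'}-\bar u_x)^2\big)+\cD^{\rm rat}(\bar u_x)&\le\Lambda^Ce_x(u),\label{eq:C1}\\
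\mu_x\big((u-\bar u)^2\big)&\le\Lambda^C\Gamma e_x(u)+C\delta.\label{eq:C2}
\end{align}
\end{lem}
\begin{proof}
Suppose that $W'_x$ contains a droplet and $x$ is not crowded. Then there is exactly one marker within distance $200\ell$ of $x$, it is within distance $102\ell$, and $u_{x'}=u_x$. By Lemmas \ref{lem:rattler}(c) and \ref{lem:marker}, a legal flip within distance $300\ell$ of $x$ between two such configurations is a transition of the reduced chain. Crowded configurations are controlled by \eqref{eq:two}. Hence
\[
\pi\big(\cD_{W'_x}(u_x)\big)\le\Lambda^C\rho\,e_x(u).
\]

Apply Proposition \ref{prop:poincare} to $f=u_x$ in $W'_x$, conditionally on the outside, so that $\bar f$ is a function of $\eta\setminus W'_x$. By \eqref{eq:P1} and Jensen's inequality,
\begin{equation}\label{eq:C3}
\pi\big((\bar u_{x'}-\bar f)^2\big)\le\pi\big((u_{x'}-\bar f)^2\,\big|\,\cS_{x'}\big)\le\Lambda^Ce_x(u).
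\end{equation}
This bounds the first term of \eqref{eq:C1}, and the contribution of the sites of $W'_x$ to the second.

The rate of a rattler flip outside $W'_x$ does not depend on $\eta\cap W_x$. By Jensen's inequality, we may thus replace $\bar u_x$ by $u_x$ and $\pi$ by $\pi(\cdot\,|\,\cS_x)$ in its contribution. Flips within distance $300\ell$ of $x$ are treated as above, and the others do not affect the markers within distance $200\ell$. Since $\rho/\pi(\cS_x)\le\Lambda$, we obtain \eqref{eq:C1}.

Finally, $\bar u_x-\bar f$ is independent of $\cM_x$. Therefore \eqref{eq:C2} follows from \eqref{eq:P2} and \eqref{eq:C3}.
\end{proof}

\subsection{Resampling the environment}
We need a way of resampling a region which commutes with the rattler dynamics. Let $\xi$ have law $\pi$. Independently for each box $B$ with $\phi(B)<\ell$, let $\sigma_B$ be a configuration in $B$ with law $\pi(\cdot\,|\,\cI(B))$. Write $\omega=(\xi,\sigma)$, and let $\eta(\omega)$ be obtained from $\xi$ by replacing the content of each rattler $B$ by $\sigma_B$. By Lemma \ref{lem:rattler}, $\eta(\omega)$ has law $\pi$.

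For a box $Y$, let $\omega_Y$ consist of $\xi\cap Y$ and of the $\sigma_B$ with lowest corner in $Y$. Let $\iota f=f(\eta(\omega))$, which defines an isometry from $L^2(\pi)$ to the functions of $\omega$, and set
\[
P_Y=\iota^*\Pi_Y\iota .
\]

\begin{lem}\label{lem:resample}
The operator $P_Y$ is a self-adjoint Markov operator with $0\le P_Y\le1$, and it commutes with the generator of the rattler dynamics. It involves only the sites within distance $9\ell$ of $Y$. If $f$ does not depend on the sites within distance $50\ell$ of $x$, then $P_Yf$ does not depend on those within distance $40\ell$.
\end{lem}
\begin{proof}
Run FA-2f independently in each $\sigma_B$, with healthy boundary condition, and keep $\xi$ fixed. This is a reversible product dynamics, so it commutes with $\Pi_Y$. The isometry $\iota$ intertwines it with the rattler dynamics, which proves the first sentence.

Given $\eta(\omega)=\eta$, we sample $\xi$ by resampling the contents of the rattlers of $\eta$. We set $\sigma_B=\eta\cap B$ for rattlers and sample the other $\sigma_B$ afresh. Both this procedure and the map $\omega\mapsto\eta(\omega)$ have range $3\ell$, which proves the rest.
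\end{proof}

\subsection{The variance bound}
Set $\theta_0=\Gamma^{-2}$. The next proposition is the main step of the proof.

\begin{prop}\label{prop:self}
Fix $A>0$ and let $q$ be small enough. For $\rho\le\theta\le\theta_0$ and $h:\T\to[-1,1]$, let $u(x,\eta)=\E_{x,\eta}[h(X_\tau)]$ for the reduced chain, where $\tau$ has rate $\theta$. Then
\[
\Av\var_{\mu_x}(u)\le\Lambda^{-A}.
\]
\end{prop}
\begin{proof}
It suffices to obtain the bound $\Lambda^{C-A}$ with $C$ independent of $A$. We have
\begin{equation}\label{eq:res}
\theta\mu\big((u-h)v\big)+\cE(u,v)=0\qquad\text{for all }v.
\end{equation}
In particular $\cE(u)\le\theta$, so $\Av e_x(u)\le m^C\theta$. Set
\[
R=\lceil\theta^{-1/2}\Lambda^{-A}\rceil,\qquad r=\lceil\theta^{-1/2}\Lambda^{-10dA}\rceil,
\]
and note that $r^2\ge\Gamma$ and $\theta r^2\ge\delta$. Partition $\T$ into blocks $Y$ with sides between $r$ and $2r$. Let $G_x$ be the average of $\bar u_z$ over $z\in x+[0,R)^d$, viewed as a function of the independent variables $\omega_Y$. By Lemma \ref{lem:coarse}, and since $\bar u_x$ is independent of $\cM_x$,
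\begin{equation}\label{eq:split}
\Av\var_{\mu_x}(u)\le\Lambda^C(\Gamma\theta+\delta+R^2\theta)+3\Av\var_\pi(G_x).
\end{equation}
The first term is at most $\Lambda^{C-A}$. We bound the second one using Lemma \ref{lem:SS}.

\smallskip\emph{Step 1: influence.} Fix a block $Y$ and write $P=P_Y$. If $x$ is at distance more than $50\ell$ from $Y$, then $P$ commutes with the indicator of $\cM_x$ and with each near transition. By Lemma \ref{lem:resample}, it then also commutes with the sum of the far transitions. Since $0\le P\le1$, for such $x$ and any $f$ we get
\begin{equation}\label{eq:commute}
\cE_x(f,(1-P)f)\ge0,\qquad\cE_x((1-P)f)\le\cE_x(f).
\end{equation}
Moreover, $0\le1-P\le1$ as an operator on $L^2(\mu_x)$.

Let $\chi:\T\to[0,1]$ be $1/r$-Lipschitz, equal to $0$ within distance $r$ of $Y$ and to $1$ beyond distance $2r$. We use in \eqref{eq:res} the test function
\[
v=(1-P)\bar u+\chi\,(1-P)(u-\bar u).
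\]
Let $Y^+$ be the $3r$-neighbourhood of $Y$. Outside $Y^+$ we have $v=(1-P)u$, so $\cE_x(u,v)\ge0$ and
\[
\mu_x\big((u-h)v\big)=\mu_x\big(u(1-P)u\big)=:J_Y(x)\ge0 .
\]
As $|u-h|$ and $|v|$ are at most $2$, \eqref{eq:res} gives
\begin{equation}\label{eq:J}
\theta\sum_{x\notin Y^+}J_Y(x)\le\sum_{x\in Y^+}\big(4\theta+\cE_x(u)+\cE_x(v)\big).
\end{equation}

To bound $\cE_x(v)$, consider a function $f(x,\eta)=f_x(\eta)$ such that $f_x$ never depends on the sites within distance $40\ell$ of $x$. Separating near and far transitions and using independence, we get
\[
\cE_x(f)\le m^C\max_{|x'-x|\le5\ell}\pi\big((f_{x'}-f_x)^2\big)+\cD^{\rm rat}(f_x).
\]
By Lemma \ref{lem:resample}, this applies to $\bar u$ and to $P\bar u$, and $P$ does not increase the right-hand side. So \eqref{eq:C1} gives $\cE_x(\bar u)+\cE_x(P\bar u)\le\Lambda^Ce_x(u)$ for all $x$. For the second term of $v$ we use \eqref{eq:commute} and the Lipschitz bound on $\chi$. Altogether,
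\[
\cE_x(v)\le\Lambda^Ce_x(u)+m^Cr^{-2}\mu_x\big((u-\bar u)^2\big)\le\Lambda^C\big(e_x(u)+\theta\big),
\]
where the last step uses \eqref{eq:C2} and the choice of $r$. Each site lies in at most $C$ of the sets $Y^+$. Summing \eqref{eq:J} over $Y$ therefore yields
\[
\Av\sum_{Y:\,x\notin Y^+}J_Y(x)\le\Lambda^C .
\]

If $x$ is at distance more than $4r$ from $Y$, then $P_Y$ affects neither $W_x$ nor the markers within distance $200\ell$ of $x$. By Jensen's inequality,
\[
\pi\big(\bar u_x(1-P_Y)\bar u_x\big)\le\frac\rho{\pi(\cS_x)}\sum_{|x'-x|\le200\ell}J_Y(x').
\]
Each of the at most $C$ other blocks has influence at most $1$. Since $\Inf$ is convex, we conclude that
\begin{equation}\label{eq:inf}
\Av\Inf(G_x)\le\Av\Inf(\bar u_x)\le\Lambda^C .
\end{equation}

\smallskip\emph{Step 2: revealment.} Consider the following algorithm. Choose $z$ uniformly in $x+[0,R)^d$, and replace $\eta(\omega)\cap W_z$ by an independent sample of $\pi(\cdot\,|\,\cS_z)$. If there is exactly one marker within distance $200\ell$ of $z$, run the reduced chain from it and return $h(X_\tau)$. Otherwise return $0$. The conditional mean of the output given $\omega$ is $G_x$.

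By Lemma \ref{lem:rattler}, at distance more than $30\ell$ from the past trajectory the rattlers are the initial ones. They evolve independently of the rest, and no other site has flipped there. They can thus be simulated only when the trajectory approaches them. Hence the algorithm needs to read $\omega_Y$ only if $z$ or the trajectory comes within distance $300\ell$ of $Y$.

Averaged over $\omega$, the initial state of the chain has density at most $\Lambda^C|\T|R^{-d}$ w.r.t.\ $\mu$. Apply \eqref{eq:hit} with $f=1-\chi$. The probability of reading $\omega_Y$ is at most
\begin{equation}\label{eq:rev}
p=\Lambda^CR^{-d}\big(r^d+r^{d-2}/\theta\big)\le\Lambda^{C+dA-10dA(d-2)}\le\Lambda^{C-9dA},
\end{equation}
because $d\ge3$.

Lemma \ref{lem:SS} with $k=\lceil\Lambda^A\rceil$, together with \eqref{eq:inf} and \eqref{eq:rev}, gives $\Av\var_\pi(G_x)\le\Lambda^{C-A}$. We conclude by \eqref{eq:split}.
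\end{proof}

\section{Brownian motion---Proof of Theorems \ref{th:1} and \ref{th:2}}\label{sec:clt}
We construct FA-2f and both chains from the same Poisson clocks and coins. An update inspects and modifies the configuration and the tag only within distance $50\ell$. Counting sequences of rings gives the usual finite speed of propagation: for $t\ge\Lambda$, outside an event of probability $e^{-t}$, the marker stays within distance $t^2/2$ of its starting point up to time $t$, and is not influenced by anything at distance more than $t^2$ from that point. In particular, it suffices to prove the theorems on $\T$. Displacements are lifted to $\Z^d$.

For both chains, $X$ has jumps of size at most $5\ell$ at rate at most $m^C$. By reversibility, $X_t-X_0$ is half the difference of a forward and a backward martingale with such jumps \cite{LZ}. Hence
\begin{equation}\label{eq:mom}
\E_\mu|X_t-X_0|^8\le m^C(1+t)^4 .
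\end{equation}

\subsection{The lifetime---Proof of Theorem \ref{th:1}(b)}
FA-2f and the tagged chain agree before time $\zeta$. By Lemma \ref{lem:marker}, if $\zeta>0$, then at time $\zeta$ a flip within distance $2000\ell$ of the marker produces a configuration with two disjoint droplets within that distance. By stationarity and \eqref{eq:two},
\begin{equation}\label{eq:life}
\P_\mu(\zeta\le t)\le\Lambda^2\rho(1+t).
\end{equation}

Conversely, let $\theta=\rho/\Gamma$ and $u(x,\eta)=\P_{x,\eta}(\zeta>\tau)$, which vanishes when $x$ is crowded. If $k(x,\eta)$ is the rate at which the marker is lost, the resolvent equation gives $\cE^*(u)+\mu(ku^2)\le\theta$.

Consider a flip contributing to $\cD_{W'_0}(u_0)$ with $u_0(\eta)\ne0$. The marker is then uncrowded, so it is within distance $102\ell$ of $0$. If it moves to $x'$, then $u_0(\eta^y)=u(x',\eta^y)$, since both sides vanish if there is another marker within distance $200\ell$ of $0$. If it is lost, then $u_0(\eta^y)=0$ by Lemma \ref{lem:marker}. Thus $\pi(\cD_{W'_0}(u_0))\le m^C\rho\theta$.

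Apply Proposition \ref{prop:poincare} to $f=u_0$ in $W_0'$. Given $\cS_0$ and the outside of $W'_0$, the event $\cS_{10\ell e_1}$ has probability at least $\rho/\Lambda$, and it forces $u_0=0$. So \eqref{eq:P1} gives $\pi(\bar f^{\,2})\le\Lambda^C(\theta+\rho^3)/\rho\to0$, and then \eqref{eq:P2} gives $\mu(u^2)\to0$. Hence $\zeta\le\Gamma/\rho$ with probability tending to one. Together with \eqref{eq:life}, this proves (b).

\subsection{The diffusion coefficient}
For a unit vector $e\in\R^d$, define
\[
D_\theta(e)=\min_\psi\big\{\cE(e\cdot X+\psi)+\theta\mu(\psi^2)\big\},
\]
where $X$ enters through its increments. Let $f$ be the drift of $e\cdot X$. The minimiser is $(\theta-\cL)^{-1}f=e\cdot\psi_\theta$, where
\[
\psi_\theta(x,\eta)=\E_{x,\eta}[X_\tau-X_0].
\]
The function $\theta\mapsto D_\theta(e)$ is non-decreasing, with derivative $\mu((e\cdot\psi_\theta)^2)$. The martingale $e\cdot(X_t-X_0)-\int_0^tf$ has variance $2t\,\cE(e\cdot X)$, and its two terms are orthogonal, one being odd and the other even under time reversal. Averaging over $\tau$, we get
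\begin{equation}\label{eq:msd}
\E_\mu\big(e\cdot(X_\tau-X_0)\big)^2=2D_\theta(e)/\theta .
\end{equation}
The same holds for the tagged chain, with $D^*_\theta$ and $\psi^*_\theta$. We define
\[
D=D_{\theta_0}(e_1).
\]

\begin{prop}\label{prop:D}
We have $\Lambda^{-C}\le D\le m^C$. Moreover, $D^*_\theta(e)=(1+o(1))D$, uniformly in $\theta\in[\rho,\theta_0]$ and in the unit vector $e$.
\end{prop}
\begin{proof}
The upper bound follows by taking $\psi=0$. For the lower bound, take a frequency $k$ of the torus with $k^2\sim\theta_0$, and let $u=\cos(k\,e_1\cdot(x+\psi_{\theta_0}))$. Then $\cE(u)\le C\theta_0D$ and $\mu((u-\cos kx_1)^2)\le CD$. By \eqref{eq:C2}, the function $h(x)=\pi(\bar u_x)$ satisfies $\Av(h(x)-\cos kx_1)^2\le CD+o(1)$. Let $j$ be half the period of $\cos kx_1$, rounded to an integer. If $D$ is less than a small constant, then by \eqref{eq:C1},
\[
1\le\Av\big(h(x+je_1)-h(x)\big)^2\le\Lambda^Cj^2(\theta_0D+\rho).
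\]
Since $j^2\le C/\theta_0$, this gives $D\ge\Lambda^{-C}$.

Next fix $A>0$ and $\theta\in[\rho,\theta_0]$. Apply Proposition \ref{prop:self} to $\cos kx_i$ and $\sin kx_i$, with $k^2\sim\theta\Lambda^{-A/2}$. By translation invariance, the function $\E_{x,\eta}\sin(k\,e_i\cdot(X_\tau-X_0))$ has variance at most $2\Lambda^{-A}$ under $\mu$. By \eqref{eq:mom}, it differs from $k\,e_i\cdot\psi_\theta$ by at most $m^Ck^2/\theta$ in $L^2(\mu)$. As $\mu(\psi_\theta)=0$, we obtain
\[
\theta\mu(|\psi_\theta|^2)\le m^C\Lambda^{-A/2}.
\]
Taking $A$ large and integrating over $\log\theta$, we find $D_{\theta_0}(e)-D_\rho(e)=o(D)$.

We now compare the two chains up to time $t=\theta_0^{-2}$. By Lemma \ref{lem:rattler}(c), a transition of the tagged chain which the reduced chain suppresses takes place in a droplet disjoint from those with lowest corner at the marker. By stationarity, \eqref{eq:two} and finite speed of propagation, the two trajectories of $X$ agree on $[0,t]$ outside an event of probability $t^C\rho\le\sqrt\rho$. Hence \eqref{eq:mom} and \eqref{eq:msd} give $D^*_{\theta_0}(e)=D_{\theta_0}(e)+o(D)$. Since $\cE\le\cE^*$, we also have
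\[
D_\rho(e)\le D^*_\theta(e)\le D^*_{\theta_0}(e).
\]

It remains to see that the quadratic form $D^*_{\theta_0}$ is isotropic up to $o(D)$. A symmetry of the lattice preserves FA-2f and only changes the corner and the order used to define markers. Away from crowded sites, the markers of the two kinds are matched one to one at distance at most $4\ell$, in a translation covariant way. By \eqref{eq:life}, the corresponding displacements up to time $t$ can therefore be coupled to within $8\ell$, outside an event of probability $\sqrt\rho$. By \eqref{eq:mom} and \eqref{eq:msd}, $D^*_{\theta_0}$ is invariant under all lattice symmetries up to $m^C\sqrt{\theta_0}=o(D)$.
\end{proof}

\subsection{The invariance principle---Proof of Theorem \ref{th:1}(c)}
By \eqref{eq:life}, we may consider the stationary tagged chain $Z_s=(X_s,\eta_s)$. Let $\theta=1/t$ and $t_1=\theta_0^{-3}$, so that $\theta\ge\rho$ and $t\ge t_1^9$. Fix a time horizon $T$. Following \cite{KV}, we introduce the martingale
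\[
M_s=X_s-X_0+\psi^*_\theta(Z_s)-\psi^*_\theta(Z_0)-\theta\int_0^s\psi^*_\theta(Z_{s'})\,ds'.
\]

\emph{Step 1: $M$ is close to $X$.} Write $\psi^*_\theta=\psi^*_{\theta_0}+\psi$. The first term is bounded by $m^C/\theta_0=o(\sqrt{Dt_1})$. Using it as a competitor in the definition of $D^*_\theta$, we get from Proposition \ref{prop:D} that
\[
\cE^*(e\cdot\psi)+\theta\mu\big((e\cdot\psi)^2\big)\le D^*_{\theta_0}(e)-D^*_\theta(e)=o(D).
\]
In particular $\theta\mu(|\psi^*_\theta|^2)=o(D)$. Using \eqref{eq:max} and the bound $\E_\mu(f(Z_s)-f(Z_0))^2\le2s\cE^*(f)$, we obtain
\begin{equation}\label{eq:close}
\sup_{s\le Tt}\frac{|M_s-X_s+X_0|}{\sqrt{Dt}}\to0\text{ in probability},\qquad\E_\mu|M_{t_1}-X_{t_1}+X_0|^2=o(Dt_1).
\end{equation}
Moreover,
\begin{equation}\label{eq:varM}
\E_\mu(e\cdot M_{t_1})^2=2t_1\Big(D^*_\theta(e)-\theta\mu\big((e\cdot\psi^*_\theta)^2\big)\Big)=(2+o(1))Dt_1 .
\end{equation}

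With probability tending to one, $X$ moves by at most $t_1^2=o(\sqrt{Dt})$ in each interval $[jt_1,(j+1)t_1]$ before time $Tt$. So it suffices to apply the martingale functional central limit theorem \cite{Helland} to $M_{jt_1}/\sqrt{2Dt}$. We must check the Lindeberg condition, and that the sum of the conditional covariance matrices over $j\le st/t_1$ tends in probability to $s$ times the identity. By \eqref{eq:close} and \eqref{eq:varM}, we may replace the increments of $M$ by those of $X$ in both conditions. The Lindeberg condition then follows from \eqref{eq:mom}.

For the other condition, let
\[
f(x,\eta)=t_1^{-1}\E_{x,\eta}\big(e\cdot(X_{t_1}-X_0)\big)^2 .
\]
Then $\mu(f)=(2+o(1))D$. By polarisation, it remains to prove that, for each $e$ and fixed $s>0$,
\begin{equation}\label{eq:lln}
\Big\|\frac1n\sum_{j<n}f(Z_{jt_1})-\mu(f)\Big\|_2=o(D),\qquad n=\lfloor st/t_1\rfloor .
\end{equation}

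\emph{Step 2: proof of \eqref{eq:lln}.} Fix $A$ with $\Lambda^{-A}=o(D)$. By \eqref{eq:mom} we have $\mu(f^4)\le m^C$. By truncation and finite speed of propagation, $f-\mu(f)$ is thus within $\Lambda^{-A}$ in $L^2(\mu)$ of a function $\Lambda^{2A}f'$. Here $f'$ is translation invariant, has mean zero, satisfies $|f'|\le1$, and depends only on the sites within distance $t_1^2$ of the marker. Let $u=\theta(\theta-\cL^*)^{-1}f'$, so that $|u|\le1$ and $\cE(u)\le\cE^*(u)\le\theta$. By the spectral theorem,
\[
\Big\|\frac1n\sum_{j<n}f'(Z_{jt_1})\Big\|_2^2\le C(1+1/s)\,\mu(f'u)+C/n .
\]

Let $\hat f_x=\mu_x(f'\,|\,\eta\setminus W_x)$, so that $\mu_x(f'\bar u)=\pi(\hat f_x\bar u_x)$. Average this identity over $x\in[0,R)^d$, with $R=\lceil t^{1/3}\rceil$. By \eqref{eq:C2} we can replace $\bar u$ by $u$ on the left, and by \eqref{eq:C1} we can replace $\bar u_x$ by $\bar u_0$ on the right. The $\hat f_x$ are centred, and they are independent at distances larger than $2t_1^2$. Therefore
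\[
\mu(f'u)^2\le\Lambda^C\big(\Gamma\theta+\delta+R^2\theta\big)+C(t_1^2/R)^d .
\]
This is smaller than any fixed power of $1/\Lambda$, and so is $1/n$. We obtain \eqref{eq:lln}, which completes the proof of Theorem \ref{th:1}.\qed

\subsection{Several droplets---Proof of Theorem \ref{th:2}}
The events $\cM_x$ are $24\ell$-dependent. By \eqref{eq:two}, $\pi(\cM_x\cap\cM_y)\le C\Lambda\rho^2$ for $0<|x-y|\le24\ell$. The Chen--Stein method \cite{AGG} then shows that the rescaled initial markers converge to a Poisson process of unit intensity.

Since $d\ge3$, the time $t=\rho^{-2/d+o(1)}$ lies in the range of Theorem \ref{th:1}(c). Run a tagged chain from each initial marker in $\rho^{-1/d}O$, all with the same clocks and coins. The corresponding processes $M^x$ are martingales in a common filtration. The expected number of these markers is bounded. Hence any property which fails with probability $o(1)$ under $\P_\mu$ holds for all of them with probability tending to one. This applies to $\zeta>Tt$ and to the conditions checked above. By the martingale central limit theorem, applied conditionally on the initial configuration, it only remains to show that the conditional covariances of the increments of $M^x$ and $M^y$, $x\ne y$, add up to $o(Dt)$ in probability.

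By \eqref{eq:close} and the Cauchy--Schwarz inequality, we may replace these by the conditional expectations of products of increments of $X^x$ and $X^y$. By \eqref{eq:two}, the probability that a tagged marker has another marker within distance $3t_1^2$ at one of the times $jt_1\le Tt$ is at most $Tt\,t_1^C\rho=o(1)$. When two markers are farther apart, their next increments depend on disjoint sets of clocks and coins, outside an event of probability $2e^{-t_1}$. Up to a negligible error, we are thus left with the products of their conditional means. The increments of $M^x$ and $M^y$ have conditional mean zero, so by \eqref{eq:close} these products add up to $o(Dt)$ in probability.\qed

\appendix
\section{Proof of Proposition \ref{prop:typical}}
We use the hierarchy method of Holroyd \cite{Holroyd}, with small steps as in \cite{GHM}. In two dimensions, the fact that droplets essentially grow from a single seed is known in a much sharper form \cite{HTe}.

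\subsection{The cost of growth}
\begin{lem}\label{lem:help}
Consider $k$ sequences of sets, all the sets being disjoint, where the $j$-th sequence consists of $l_j$ sets with $z_jm^{d-1}$ sites each. Let $Z$ be a set of sites, each of which \emph{helps} at most $d$ of these sets, including any set containing it. Consider the event that $|\eta\cap Z|\ge N$ and that, of any two consecutive sets, one is occupied or is helped by a site of $\eta\cap Z$. For $0<\varepsilon\le1$, its probability is at most
\[
\exp\Big(-\sum_jl_jg(z_j+\varepsilon)-N+C\varepsilon^{-d}(k+q|Z|)\Big).
\]
\end{lem}
\begin{proof}
Condition on $\eta\cap Z$, of size $n$, and delete the sets it helps. At most $dn$ sets are deleted and at most $k+dn$ runs remain. By \eqref{eq:gap}, the conditional probability is at most
\[
\exp\Big(-\sum_jl_jg(z_j+\varepsilon)+(k+2dn)g(\varepsilon)\Big).
\]
Multiply by $e^{n-N}$ and average, using $e^{2g(\varepsilon)}\le C/\varepsilon$.
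\end{proof}

A \emph{route} is a piecewise linear, coordinatewise non-decreasing curve $a(\cdot)$ in $[0,\infty)^d$. Let $z_i(a)=m^{1-d}\prod_{j\ne i}a_j$. For a non-increasing function $h\ge0$, the \emph{$h$-cost} of the route is $\sum_i\int h(z_i(a))\,da_i$. Set $\varepsilon_0=m^{-1/(100d)}$ and $\hat g=g(\cdot+\varepsilon_0)$. Let $\cW(S,R)$ be the infimum of the $\hat g$-cost over routes from $a(S)$ to $a(R)$, and $\cW(R)$ the infimum over routes from $0$ to $a(R)$.

Routes can be \emph{grafted} as follows. Let $S$ and $B$ interact, let $S'=[S\cup B]$, and let $a(\cdot)$ be a route from $0$ to $a(B)$. The route $\min(a(S)+a(\cdot),a(S'))$ dominates $a(\cdot)$ and has smaller increments. By \eqref{eq:span}, it ends within distance $1$ of $a(S')$. Completing it, we get a route from $a(S)$ to $a(S')$ whose $h$-cost exceeds that of $a(\cdot)$ by at most $d\,h(0)$, for every $h$. In particular,
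\begin{equation}\label{eq:graft}
\cW(S,S')\le\cW(B)+d\,\hat g(0).
\end{equation}

To bound costs from below, write $\hat g=\int_0^\infty h_z\,\hat g''(z)\,dz$, where $h_z=(z-\cdot)_+$. Set $t=mz^{1/(d-1)}$. Suppose that a route from $0$ passes through a point $a^t$ whose coordinates add up to $t\cdot d$. Stopping there and dropping the positive part, we see that its $h_z$-cost is at least
\begin{equation}\label{eq:hinge}
m^{1-d}\Big((d-1)t^d+\Big(t^d-\prod_ia^t_i\Big)\Big).
\end{equation}
By the inequality of arithmetic and geometric means, the inner bracket is non-negative. It is at least $t^{d-2}(\Delta/d)^2$ if two coordinates of $a^t$ differ by $\Delta$.

Integrating by parts gives
\[
\int_0^\infty(d-1)z^{d/(d-1)}\hat g''(z)\,dz=d\int_0^\infty\hat g(u^{d-1})\,du\ge d\int_{\varepsilon_0^{1/(d-1)}}^\infty g(u^{d-1})\,du .
\]
Using \eqref{eq:g}, we conclude that, for $z_*\ge2$,
\begin{equation}\label{eq:main}
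\int_0^{z_*}m^{1-d}(d-1)t^d\,\hat g''(z)\,dz\ge d\lambda_dm-\tfrac12m^{1-2\gamma}-Cmz_*^2e^{-2z_*}.
\end{equation}
This is a lower bound on $\cW(R)$ whenever $\phi(R)\ge dmz_*^{1/(d-1)}$.

\subsection{Spanning probabilities---Proof of (a)}
Part (a) follows from \eqref{eq:main}, with $z_*=(\log m)^{d-1}$, and the next lemma.

\begin{lem}\label{lem:hier}
Let $R$ be a box with $b<\phi(R)\le2dL$.
\begin{enumerate}
\item We have $\pi(\cI(R))\le e^{-\cW(R)}$.
\item Let $S\subset R$ be a box and $\cA$ an increasing event. The probability that $R$ has a merging tree with a node $S$ whose leaves witness $\cA$ is at most $\pi(\cA)\exp(-\cW(S,R)+m^{3/5})$.
\end{enumerate}
\end{lem}
\begin{proof}
We argue by induction on $\phi(R)$, starting with (b). Follow the ancestors of $S$, stopping each time $\phi$ has increased by more than $b$. This cuts the branch into at most $CK$ steps $S'\subset S''$ of two kinds. Either $\phi(S'')-\phi(S')\le2b$, or the step is a single merger with a box $B\subsetneq R$ such that $\phi(B)>b$. Different steps are witnessed by disjoint sets of leaves, so their probabilities multiply by the van den Berg--Kesten inequality.

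By (a) for $B$ and \eqref{eq:graft}, a merger has probability at most $m^Ce^{-\cW(S',S'')}$. In a step of the first kind, no two consecutive slices of $S''$ avoiding $S'$ are empty. Apply Lemma \ref{lem:help} with $\varepsilon=\varepsilon_0$ and $N=0$ to the parts of these slices which face $S'$. We take for $Z$ the remaining sites of $S''\setminus S'$, each helping the slices containing it. Since $q|Z|\le Cqb^2L^{d-2}\le C(\log m)^{d-2}$, the step has probability at most $\exp(-\cW(S',S'')+m^{1/50})$. There are at most $m^{CK}$ choices for all the boxes, so (b) follows.

If $\phi(R)\le2m^{2/3}$, then \eqref{eq:gap} in the longest direction gives
\begin{equation}\label{eq:seed}
\pi(\cI(R))\le m^{-\phi(R)/(7d)}\le e^{-\cW(R)-\phi(R)},
\end{equation}
because $\cW(R)\le\phi(R)\hat g(0)$. Otherwise, the main branch has a node $S$ with $m^{2/3}\le\phi(S)<2m^{2/3}$. Apply (b) with $\cA=\cI(S)$, use \eqref{eq:seed} for $S$, and sum over $S$.
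\end{proof}

\subsection{Typical droplets---Proof of (b)}
For $\eta\in\cG_W$, choose a droplet as in the definition of $\cG_W$ and a merging tree for it. Let $T_0\subset T_1\subset\cdots$ be its main branch, and $R^*$ the first of these boxes with $\phi\ge dL$. Let $n_*$ be the first $n$ with $(m_n/m)^{d-1}\ge\alpha\log m$. In Steps 1 to 4 we discard a bounded number of events, each of probability at most $\rho_0\exp(-m^{1-\gamma/4})$. Their union has probability less than $\rho_0\delta^2$. Recall that $2d\kappa=\gamma/4$.

\smallskip\emph{Step 1: the main branch is a growth sequence.} Suppose that a node $S$ of the main branch has children $B_1,B_2$ which both satisfy $\phi\ge w$. If $S$ lies above $R^*$, then $R^*$ and a box with $w\le\phi<2w$ are spanned disjointly. By \eqref{eq:gap}, the latter is internally spanned with probability at most $e^{-w}$. By (a), we may discard this case.

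Otherwise, by Lemma \ref{lem:hier}, the probability for given boxes is at most
\[
\exp\big(-\cW(B_1)-\cW(B_2)-\cW(S,R^*)+m^{3/5}\big).
\]
Take routes for these three costs. For $t\le w/d$, the bound \eqref{eq:hinge} applies to each of the first two. For $w/d<t\le L$, it applies to the route obtained by grafting the second onto the first and continuing with the third. By \eqref{eq:g}, we gain at least $m(w/m)^{2d-1}/C\ge2m^{1-\gamma/4}$ over \eqref{eq:main}. So we may discard this case too.

\smallskip\emph{Step 2: the small boxes are nearly cubes.} Suppose that some $T_j$ with $\phi(T_j)\le2dm_{n_*}$ has two sides differing by more than $w$. For given boxes, this has probability at most $\exp(-\cW(T_j)-\cW(T_j,R^*)+m^{3/5})$. Consider a route through $a(T_j)$. For $t$ between $\phi(T_j)/d$ and $(\phi(T_j)+w/2)/d$, two coordinates of $a^t$ differ by at least $w/2$, and $\hat g''(z)\ge m^{-C\alpha}$. The inner bracket in \eqref{eq:hinge} thus gains at least $m^{1-C\alpha}(w/m)^{2d-1}\ge2m^{1-\gamma/4}$, since $\alpha$ is small. We discard this event.

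For $n\le n_*$, let $R_n$ be the first $T_j$ with all sides at least $m_n$. By Steps 1 and 2, $\phi(R_n)\le dm_n+(d+1)w$. Choose nested cubes $Q_n\subset R_n$ of side $m_n$, with $T_0\subset Q_0$. Then $R_n$ lies within distance $(d+1)w$ of $Q_n$.

\smallskip\emph{Step 3: these cubes have few defects.} For $1\le n\le n_*$, consider the sites within distance $(d+1)w$ of $Q_n$ which lie in the hyperplane of a section of $(Q_{n-1},Q_n)$ but not in that section. Let $Z$ be the set of all these sites, each helping the sections whose hyperplanes contain it. Then $q|Z|\le Cw(\log m)^{d-1}$.

Since $R_n$ is internally spanned, of any two consecutive empty sections one is helped by a site of $\eta\cap Z$. The pairs $(Q_{n-1},Q_n)$, $n\le n_*$, therefore have at most $2d(n_*+|\eta\cap Z|)$ defects in total. Comparison with an integral gives
\[
db\sum_{n=1}^{n_*}g\Big(\Big(\frac{m_{n-1}-2}m\Big)^{d-1}+m^{-\alpha}\Big)\ge d\lambda_dm-m^{1-\alpha/d}.
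\]
Apply Lemma \ref{lem:help} with $\varepsilon=m^{-\alpha}$ and $N=N_0$, and sum over the at most $m^{CK}$ choices of the cubes. For $\alpha$ small, the probability that $|\eta\cap Z|\ge N_0$ is at most $\rho_0e^{-N_0/2}$. We discard this event, so that there are at most $CN_0$ defects.

\smallskip\emph{Step 4: the large scales have few defects.} Discard the event that $W$ contains an empty axis-parallel segment of $\lceil\ell/d\rceil$ sites. The droplet can then absorb single infections until it fills $W$, growing along its longest side last. In this way we extend the growth sequence $(T_j)$ up to $W$.

Write $H_0=R_{n_*}$. By Lemma \ref{lem:hier} and \eqref{eq:main}, each possible value of $H_0$ is internally spanned with probability at most $\rho_0\exp(m^{1-3\alpha/2})$. For each such value, we may therefore discard $m^C$ events which depend only on the sites outside $H_0$ and have probability at most $\exp(-m^{1-\alpha})$ each. In this way we ensure the following for every direction $i$.
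\begin{enumerate}[label=(\roman*)]
\item Let $H\subset R\subset W$ be boxes such that $H_0$ lies within distance $(d+1)w$ of $H$. If the sections of $(H,R)$ in direction $i$ have $z'm^{d-1}$ sites, then at most $C(a_i(R)e^{-2z'}+m^{1-\alpha})$ of them are defects.
\item If $H_0\subset R\subset W$ and $R$ is internally spanned, then $a_i(R)e^{-2z}\le4m^{1-\alpha}$, where $z=z_i(a(R))$.
\end{enumerate}
For (i), at most $Cw$ sections meet $H_0$. Among the others, the number of pairs of consecutive empty sections is a sum of two binomial variables with means at most $a_i(R)e^{-2z'}$, and we use Chernoff's bound. For (ii), note that $z\ge\alpha\log m$. A box violating the inequality thus has $a_i(R)\ge4m^{1+\alpha}$. It then has at least $a_i(R)/4$ disjoint pairs of consecutive slices avoiding $H_0$, and the probability that none of these pairs is empty is at most $\exp(-m^{1-\alpha})$.

Let $H_{j+1}$ be the first box of the growth sequence with some side at least $1+1/\log m$ times the corresponding side of $H_j$, or $W$ if there is none. We reach $W$ after at most $C(\log m)^2$ steps, and in each of them every side grows by a factor at most $1+2/\log m$. For the pair $(H_j,H_{j+1})$ we thus have $z'\ge z(1-C/\log m)$. If $z\le C\log m$, then $e^{-2z'}\le Ce^{-2z}$, and otherwise $a_i(H_{j+1})e^{-2z'}\le1$. By (i) and (ii), each of these pairs has at most $Cm^{1-\alpha}$ defects.

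Complete $Q_0,\dots,Q_{n_*}$ to a standard sequence $\bQ$ in $W$, using cubes with the same lowest corner as $Q_{n_*}$. For $n_*\le n<K$, a defect of $(Q_n,Q_{n+1})$ is either the last section of its tube or contains a defect of $(Q_{n_*},Q_K)$. Apply (i) to $(Q_{n_*},Q_K)$, $(Q_K,Q_{K+1})$ and $(Q_{K+1},W)$. Together with Step 3, this shows that adding at most $CN_0$ infections to $\eta$ produces a configuration in $\cS^W_\bQ$.

\smallskip\emph{Step 5: the defects can be filled by legal flips.} Let $U_0\subset\dots\subset U_J=W$ be the sequence $Q_0,\dots,Q_{n_*},H_0,H_1,\dots$, so that $J\le CK$. Let $Y_j$ consist of $Q_0$ and one site of each defect of $(U_0,U_1),\dots,(U_{j-1},U_j)$. By Steps 2 to 4, $|Y_J|\le CN_0$. By Lemma \ref{lem:extend}, $U_j$ is $CK$-mobile in $\eta\cup Y_j$.

The cube $Q_0$ lies in the internally spanned box $R_0$, so its sites are $Cw$-accessible in $\eta$ by Lemma \ref{lem:access}. For each $j<J$, the growth sequence contains a box $T\supset U_{j+1}$ such that $(U_j,T)$ has at most $CN_0$ defects. Indeed, if $U_{j+1}=Q_n$ we take $T=R_n$, for which there are at most $Cw$ sections, and otherwise we take $T=U_{j+1}$. By Lemma \ref{lem:growth}, all sites of $U_{j+1}$ are $CN_0$-accessible in $\eta\cup Y_j$.

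We can therefore pass from $\eta$ to $\eta\cup Y_0,\ \eta\cup Y_1,\dots,\eta\cup Y_J$ in turn, always staying within $CN_0$ operations of $\eta$. In the last configuration $W$ is $CK$-mobile, so we can add the infections required by Step 4 and reach $\cS^W_\bQ$.\qed

\begin{thebibliography}{99}
\bibitem{AL} M. Aizenman and J. L. Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988).
\bibitem{AK} S. Armstrong and T. Kuusi, \emph{Renormalization group and elliptic homogenization in high contrast}, Invent. Math. (2025).
\bibitem{AKL} S. Armstrong, T. Kuusi and A. Loher, \emph{Homogenization at a polynomial scale in high contrast}, arXiv:2609.27647.
\bibitem{AGG} R. Arratia, L. Goldstein and L. Gordon, \emph{Two moments suffice for Poisson approximations: the Chen--Stein method}, Ann. Probab. \textbf{17} (1989).
\bibitem{BBDM} J. Balogh, B. Bollob\'as, H. Duminil-Copin and R. Morris, \emph{The sharp threshold for bootstrap percolation in all dimensions}, Trans. Amer. Math. Soc. \textbf{364} (2012).
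\bibitem{BBM} J. Balogh, B. Bollob\'as and R. Morris, \emph{Bootstrap percolation in three dimensions}, Ann. Probab. \textbf{37} (2009).
\bibitem{CMRT} N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008).
\bibitem{FA} G. H. Fredrickson and H. C. Andersen, \emph{Kinetic Ising model of the glass transition}, Phys. Rev. Lett. \textbf{53} (1984).
\bibitem{GHM} J. Gravner, A. E. Holroyd and R. Morris, \emph{A sharper threshold for bootstrap percolation in two dimensions}, Probab. Theory Related Fields \textbf{153} (2012).
\bibitem{CBSEP} I. Hartarsky, F. Martinelli and C. Toninelli, \emph{Coalescing and branching simple symmetric exclusion process}, Ann. Appl. Probab. \textbf{32} (2022).
\bibitem{HMT} I. Hartarsky, F. Martinelli and C. Toninelli, \emph{Sharp threshold for the FA-2f kinetically constrained model}, Probab. Theory Related Fields \textbf{185} (2023).
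\bibitem{HTe} I. Hartarsky and A. Teixeira, \emph{Bootstrap percolation is local}, arXiv:2404.07903.
\bibitem{HT} I. Hartarsky and C. Toninelli, \emph{Kinetically constrained models}, arXiv:2412.13634.
\bibitem{Helland} I. S. Helland, \emph{Central limit theorems for martingales with discrete or continuous time}, Scand. J. Statist. \textbf{9} (1982).
\bibitem{Holroyd} A. E. Holroyd, \emph{Sharp metastability threshold for two-dimensional bootstrap percolation}, Probab. Theory Related Fields \textbf{125} (2003).
\bibitem{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986).
\bibitem{LZ} T. J. Lyons and W. A. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque \textbf{157--158} (1988).
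\bibitem{Reiter} J. Reiter, \emph{Statics and dynamics of the two-spin-facilitated kinetic Ising model}, J. Chem. Phys. \textbf{95} (1991).
\bibitem{SS} O. Schramm and J. E. Steif, \emph{Quantitative noise sensitivity and exceptional times for percolation}, Ann. of Math. \textbf{171} (2010).
\bibitem{TBF} C. Toninelli, G. Biroli and D. S. Fisher, \emph{Cooperative behavior of kinetically constrained lattice gas models of glassy dynamics}, J. Stat. Phys. \textbf{120} (2005).
\end{thebibliography}
\end{document}
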